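\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Ha{\mathcal{H}}
\def\Nn{\mathcal{N}}
\def\M{\mathbf{M}}
\def\Sz{\mathbf{S}}
\def\m{\mathbf{m}}
\def\p{\partial}
\def\om{\omega}
\def\e{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Size minimizing solutions to Plateau's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The size of an integral current is its area counted without multiplicity. Minimizing size is a version of Plateau's problem that keeps the classical boundary operator and allows triple junctions. The existence of a minimizer has been open even for a smooth curve in $\R^3$. We prove that every closed oriented $C^1$ submanifold of codimension two in $\R^n$, $n\ge3$, bounds a size minimizing integral current. In fact every set of least area that meets all linking loops is, up to a null set, the support of such a current. In $\R^3$ the same holds for bi-Lipschitz links, and for $C^2$ links with arbitrary integer multiplicities. Some regularity is necessary. We construct a rectifiable Jordan curve in $\R^3$, smooth except at one point, that bounds no size minimizer, and similar examples for $k$-currents in $\R^n$ whenever $2\le k<n$.
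\end{abstract}

\section{Introduction}

A solution to Plateau's problem should have a boundary, and it should be free to form the junctions seen in soap films. Integral currents meet both demands if mass $\M$ is replaced by \emph{size}. The size $\Sz(T)$ of a $k$-current $T$ is the $\Ha^k$ measure of the set where its multiplicity is nonzero. Three sheets with multiplicities $1$, $1$, $2$ can then meet without creating boundary, and each is paid for once.

Let $Z$ be an integral $(n-2)$-cycle in $\R^n$ with support $\Gamma$. We say that a closed set \emph{spans} $Z$ if it meets every smooth loop in $\R^n\setminus\Gamma$ whose linking number with $Z$ is nonzero. Four questions arise.
\begin{enumerate}
\item Is there a spanning set of least area?
\item Does such a set carry an integral current with boundary $Z$?
\item Is there an integral current of least size with boundary $Z$?
\item How rough may $Z$ be?
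\end{enumerate}

The compactness theorem of Federer and Fleming \cite{FF} does not answer (3), because size does not bound mass. Harrison \cite{Har} introduced a linking test and obtained an area minimizer with a boundary in the much larger complex of differential chains. There a film is a dipole layer, and its boundary is a dipole version of the wire. Her test uses only loops of linking number one, so it also admits nonorientable films. Question (1) was then answered for closed sets by Harrison and Pugh \cite{HP} and, for any homotopy invariant family of test loops, by De Lellis, Ghiraldin and Maggi \cite{DGM}. Brakke \cite{Bra} and Tissot \cite{Tis} find minimizing sets by means of covering spaces. Reifenberg's homological problem \cite{Rei} was solved with integer coefficients by De Pauw \cite{DP} for curves in $\R^3$ and by Fang \cite{Fan} in general. Its infimum is compared with that of size in \cite{FFL}.

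None of these results puts a current of finite mass on the minimizing set. Morgan \cite{Mor} answered (3) for smooth $\Gamma$ lying on the boundary of a convex body, and De Pauw and Hardt \cite{DH} studied energies between mass and size. Without convexity, (3) is recorded as open in \cite{Dav1,Fan,FFL}, even for a smooth curve in $\R^3$. One obstacle is that the film is not understood near the wire. De Lellis and Glaudo \cite{DG} have classified the boundary tangent cones in $\R^3$ that contain the tangent line, but the local topology is unknown where a triple junction runs along the wire \cite{Dav2}. For this reason the existence theorem of David and Labourie \cite{DL} for the related sliding problem also assumes a form of convexity.

We answer (2) and (3) without convexity, in every dimension.

\begin{thm}\label{main}
Let $Z$ be one of the following:
\begin{itemize}
\item[(a)] a compact oriented $(n-2)$-dimensional $C^1$ submanifold of $\R^n$ without boundary, $n\ge3$, not necessarily connected;
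\item[(b)] a finite union of disjoint oriented bi-Lipschitz images of the circle in $\R^3$;
\item[(c)] an integer combination of finitely many disjoint $C^2$ embedded circles in $\R^3$.
\end{itemize}
Then there is an integral current $T$ of least size with $\p T=Z$. The set $\spt T$ is a spanning set of least area, and $\Ha^{n-1}(\spt T)=\Sz(T)$. Conversely, every spanning set of least area agrees, up to an $\Ha^{n-1}$-null set, with the support of such a current.
\end{thm}

Every integral cycle bounds a mass minimizer, and one might hope for the same statement about size. It is false.

\begin{thm}\label{counter}
For $2\le k<n$ there is an oriented topological $(k-1)$-sphere in $\R^n$, of finite $\Ha^{k-1}$ measure and smooth except at one point, which bounds no integral current of least size. In particular there is such a rectifiable Jordan curve in $\R^3$.
\end{thm}

The proof of Theorem \ref{main} uses no boundary regularity theory. We write the film as the jump set of a branch $v$ of the angle around $\Gamma$, so that multiplicities are jumps of $v$. Subtracting an integer $k$ from $v$ on $\{v>t\}$ erases, all at once, the sheets of multiplicity $k$ that straddle the level $t$. This bounds the variation of $|v|$ by $3$ times a weighted integral of $|v|$ (\S\ref{shift}). Hardy's inequality bounds that integral by about $1/2\pi$ times the variation (\S\ref{hardy}), and the estimate closes because $3<2\pi$. Cases (b) and (c) are treated in \S\ref{curves}, and Theorem \ref{counter} in \S\ref{example}. We do not settle existence for smooth boundaries of higher codimension.

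\section{Lifts of the angle function}\label{lifts}

\subsection{Currents and step functions}

We write $\Ha=\Ha^{n-1}$, and $|E|$, $P(E;U)$, $\p^*E$ for Lebesgue measure, perimeter in $U$ and reduced boundary. The jump set of $u$ is $J_u$. We use the calculus of $BV$ functions as in \cite{AFP}. Integral currents have compact support.

By the Hodge star, an $(n-1)$-current of finite mass is an $\R^n$-valued measure $\mu$. The components of its boundary are, up to sign, $\p_j\mu_i-\p_i\mu_j$. The integral $(n-1)$-cycles are the measures $Du$ with $u\in BV(\R^n;\Z)$ compactly supported. An integral current is locally of this form away from its boundary \cite[4.5.17]{Fed}.

A \emph{step function} on an open set $U$ is a measurable $u:U\to\Z$ with $\sum_lP(\{u=l\};U)<\infty$. Sums of step functions are step functions, and so are integer valued $BV$ functions. By \cite[Theorem 4.17]{AFP}, a step function has a finite approximate limit or two finite one-sided limits at $\Ha$-almost every point, and
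\begin{equation}\label{per}
2\Ha(J_u\cap U)=\sum_lP(\{u=l\};U).
\end{equation}
By the isoperimetric inequality, a step function on $\R^n$ is constant outside a set of finite volume.

\subsection{The angle function}

In \S\S\ref{lifts}--\ref{shift}, $n\ge3$ and $Z$ is any integral $(n-2)$-cycle whose support $\Gamma$ is $\Ha$-null. Put $d=\dist(\cdot,\Gamma)$. The \emph{Biot--Savart field} of $Z$ is the convolution of $Z$ with a kernel that is smooth away from $0$ and homogeneous of degree $1-n$, as in \eqref{BS} below. By Gauss' formula its periods are, up to sign, linking numbers. The field of an oriented $(n-2)$-plane has length $1/(2\pi r)$ at distance $r$ from the plane.

\begin{lem}
There is a smooth $\phi:\R^n\setminus\Gamma\to\R/\Z$, vanishing outside a ball, such that $\om=\nabla\phi$ is integrable and $\p\om=Z$. The field $\om$ has the same periods as the Biot--Savart field, and equals it on $\{d<1\}$.
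\end{lem}

\begin{proof}
Let $\mu$ be an integral current with boundary $Z$, let $G$ be the fundamental solution of the Laplacian, and put $w=\dv(G*\mu)\in L^1_{loc}$. The Biot--Savart field is $\mu-Dw$, with components
\begin{equation}\label{BS}
\sum_j\p_jG*(\p_j\mu_i-\p_i\mu_j).
\end{equation}
It is locally integrable, and smooth off $\Gamma$. Near a point outside $\Gamma$ we have $\mu=Du$ with $u$ integer valued, so $u-w$ is smooth there. Take a smooth compactly supported $\chi$ equal to $1$ near $\spt\mu\cup\{d\le1\}$, and let $\phi=-\chi w$ mod $1$. Then $\om=\mu-D(\chi w)$, which differs from \eqref{BS} by the gradient of a smooth function.
\end{proof}

Fix an open ball $\Omega$ about the origin containing $\{d\le1\}$ and the closure of $\{\phi\neq0\}$.

\subsection{Lifts}

By Sard's theorem and the coarea formula, $\phi$ has a regular value $s\in(0,1)$ with $\Ha(\phi^{-1}(s))<\infty$. Let $v_0$ be the representative of $\phi$ in $[s-1,s)$. It is a bounded $SBV$ function with gradient $\om$ \cite[Proposition 4.4]{AFP}, and it vanishes outside $\Omega$.

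\begin{defn}
A \emph{\textbf{lift}} is a function $v=v_0+u$, where $u$ is a step function on $\R^n$. Its \emph{\textbf{area}} is $A(v)=\Ha(J_v)$. On $J_v$ we denote the one-sided limits by $v^-<v^+$ and the unit normal pointing toward $v^+$ by $\nu$. The integer $\theta=v^+-v^-$ is the \emph{\textbf{multiplicity}}.
\end{defn}

After adding an integer, we always assume $v=0$ outside a set of finite volume. If $U$ is a ball whose closure misses $\Gamma$, and $\phi_U$ is a smooth real branch of $\phi$ on $U$, then $v-\phi_U$ is a step function on $U$ with the same jumps as $v$.

Let $g$ be continuous, piecewise linear and constant near $\pm\infty$, with $g(0)=0$. Truncating $u$ at a high level does not change $g(v)$. Hence $g(v)\in BV(\R^n)$ and
\begin{equation}\label{chain}
Dg(v)=g'(v)\,\om\,dx+\big(g(v^+)-g(v^-)\big)\nu\,\Ha\llcorner J_v .
\end{equation}
In particular $\{v>t\}$ has finite perimeter for almost every $t$. Put
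\[ p(t)=\Ha(\p^*\{v>t\}\setminus J_v). \]
The coarea formula, applied to truncations of $v$ on the complement of $J_v$, gives
\begin{equation}\label{coarea}
\int\rho(t)p(t)\,dt=\int\rho(v)|\om|\,dx\qquad\text{for all Borel }\rho\ge0.
\end{equation}

\begin{prop}\label{dict}\mbox{}
\begin{enumerate}
\item For each lift $v$, the set $K_v=\Gamma\cup\spt(\Ha\llcorner J_v)$ spans $Z$.
\item If $K$ spans $Z$ and $\Ha(K)<\infty$, some lift has $J_v\subset K\cup\Gamma$.
\item If $K_v$ is bounded and $\int_{J_v}\theta\,d\Ha<\infty$, then $T_v=\om-Dv$ is an integral current with boundary $Z$, size $A(v)$ and support $K_v$.
\item Every integral current with boundary $Z$ equals $T_v$ for some such lift.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Off $K_v$ the step functions $v-\phi_U$ are locally constant. So $\om$ has a primitive there, and its periods vanish.

(2) On each component of $\R^n\setminus(K\cup\Gamma)$ choose a continuous real branch $v$ of $\phi$. The level sets of $v-v_0$ have their boundaries in $K\cup\Gamma\cup\phi^{-1}(s)$, which has finite area, so they have finite perimeter. No point lies in the reduced boundary of three of them. Thus $v-v_0$ is a step function.

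(3) Apply \eqref{chain} to truncations and pass to the limit. This gives $v\in BV$ and $T_v=-\theta\nu\,\Ha\llcorner J_v$. Moreover $\p T_v=\p\om=Z$.

(4) If $\p T=Z$, then $T_{v_0}-T=Du$ with $u\in BV(\R^n;\Z)$ compactly supported. Take $v=v_0+u$.
\end{proof}

\section{Lifts of least area}

Call a lift \emph{minimal} if it minimizes $A$. The two propositions of this section are essentially known; compare \cite{Bra,Tis}. Bellettini, Marziani and Scala \cite{BMS} prove the existence of jump minimizing lifts for circle valued maps of class $SBV^p$, and show that these lifts need not have bounded variation. We give short proofs in our setting.

\subsection{Compactness}

\begin{prop}\label{exist}
A minimal lift exists.
\end{prop}

\begin{proof}
Let $v_j=v_0+u_j$ be a minimizing sequence. By the divergence theorem for $x/|x|^n$, the outer trace of $\{u_j\ne0\}$ on $\p\Omega$ has area at most $P(\{u_j\neq0\};\R^n\setminus\overline\Omega)$. So we may set $u_j=0$ outside $\Omega$ without increasing $A$.

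Let $E^j_1,E^j_2,\dots$ be the level sets of $u_j$ in $\Omega$, ordered by decreasing volume, and let $E_0^j=\R^n\setminus\Omega$. Let $c^j_i$ be the value of $u_j$ on $E_i^j$, chosen arbitrarily if this set is empty. By \cite[Theorem 4.19 and Remark 4.20]{AFP}, along a subsequence $E^j_i\to E_i$ in measure, where the $E_i$ partition $\R^n$ and have summable perimeters. We may also assume that each difference $c^j_i-c^j_{i'}$ is eventually constant or tends to $\pm\infty$. Call $i,i'$ equivalent in the first case.

For each class $a$, let $G_a=\bigcup_{i\in a}E_i$, and let $e^j_a=c^j_i$ for one fixed $i\in a$. There is a step function $u$, constant on each $E_i$, such that $u_j-e^j_a\to u$ in measure on $G_a$. Put $v=v_0+u$.

Let $U$ be a ball whose closure misses $\Gamma$. Within $U$,
\[ \{v_j-\phi_U=l+e^j_a\}\to G_a\cap\{v-\phi_U=l\}\quad\text{in measure}. \]
Finitely many distinct pairs $(a,l)$ give distinct numbers $l+e^j_a$ when $j$ is large. Lower semicontinuity of perimeter and \eqref{per} therefore give $\Ha(J_v\cap U)\le\liminf\Ha(J_{v_j}\cap U)$. Covering almost all of $J_v$ by disjoint balls of this kind, we get $A(v)\le\liminf A(v_j)$.
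\end{proof}

\subsection{A lower bound on density}

\begin{prop}\label{closed}
If $v$ is minimal, then $K_v$ is compact and $\Ha(K_v\setminus J_v)=0$.
\end{prop}

\begin{proof}
Suppose that $\overline{B_r}$ misses $\Gamma$ and $\Ha(J_v\cap B_r)\le\e r^{n-1}$. By the relative isoperimetric inequality, $w=v-\phi_{B_r}$ takes one value $l$ outside a set of volume $C\e^{n/(n-1)}r^n$. Let $V(\rho)=|\{w\ne l\}\cap B_\rho|$. Replacing $w$ by $l$ on $B_\rho$ shows that $\Ha(J_v\cap B_\rho)\le V'(\rho)$ for almost every $\rho<r$. Hence $V^{(n-1)/n}\le CV'$. If $\e=\e(n)$ is small, this forces $V(r/2)=0$.

Thus $\Ha(J_v\cap B(x,r))>\e r^{n-1}$ whenever $x\in K_v$ and $0<r<d(x)$. Since $A(v)<\infty$, the set $K_v$ is bounded. The second assertion holds because $J_v$ has density zero at $\Ha$-almost every point outside it.
\end{proof}

\begin{cor}\label{reduce}
If $\int_{J_v}\theta\,d\Ha<\infty$ for every minimal lift, then the conclusions of Theorem \ref{main} hold for $Z$.
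\end{cor}

\begin{proof}
By Proposition \ref{dict}, $\min A$ is a lower bound for the area of spanning sets and for the size of integral currents with boundary $Z$. If $v$ is minimal, these bounds are attained by $K_v$ and $T_v$. If $K$ is any spanning set of least area, the lift given by Proposition \ref{dict}(2) is minimal, and $K$, $J_v$, $K_v$ agree up to null sets.
\end{proof}

\section{The shift inequality}\label{shift}

In \S\S\ref{shift}--\ref{curves}, $v$ is a minimal lift. By Proposition \ref{closed} we may enlarge $\Omega$ so that $v=0$ outside it. For integers $k\ge1$, let
\[ a_k(t)=\Ha\big(\{x\in J_v:\ \theta=k,\ v^-<t<v^+\}\big). \]

\begin{lem}\label{mode}
For almost every $t$ and every $k$, $a_k(t)\le p(t)$.
\end{lem}

\begin{proof}
The function $v-k\mathbf 1_{\{v>t\}}$ is a lift. Up to a null set, its jump set lies in $J_v\cup\p^*\{v>t\}$. It does not jump at the points counted by $a_k(t)$. So its area is at most $A(v)+p(t)-a_k(t)$.
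\end{proof}

For $N>0$ put $f_N=\min(|v|,N)$.

\begin{prop}\label{three}
We have
\begin{align}
|Df_N|(\R^n)&\le3\int f_N|\om|+2\int|\om|,\label{e3}\\
\int_{J_v}\theta\,d\Ha&\le8\int|v||\om|.\label{e8}
\end{align}
\end{prop}

\begin{proof}
Let $g(t)=\min(|t|,N)$ and
\[ w_k(t)=\mathbf 1_{\{k/2<|t|<N\}}+\mathbf 1_{\{k/2<|t|<k,\ k-|t|<N\}}. \]
We claim that
\begin{equation}\label{weights}
|g(b)-g(a)|\le\int_a^bw_k\quad\text{if }b-a=k,\qquad\text{and}\qquad\sum_{k\ge1}w_k\le3g+1.
\end{equation}
For the first claim we may assume by symmetry that $b\ge|a|$. Then $g(b)-g(a)$ is the measure of the set of $s\in(|a|,b)$ with $s<N$. The first term of $w_k$ accounts for those with $s>k/2$. If $s<k/2$, then $t=k-s$ satisfies $a<k/2<t<k-|a|\le b$ and $k-t<N$, so the second term accounts for it.

For the second claim, fix $t$. The first term is nonzero for at most $2g(t)$ values of $k$. The second is nonzero only if $|t|<k<|t|+g(t)$.

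By \eqref{weights}, Lemma \ref{mode} and \eqref{coarea},
\[ \int_{J_v}|g(v^+)-g(v^-)|\,d\Ha\le\sum_k\int w_ka_k\,dt\le\int(3g+1)p\,dt=\int(3f_N+1)|\om|. \]
With \eqref{chain} this proves \eqref{e3}.

At least half of an interval of length $k$ lies in $\{|t|>k/4\}$. Therefore
\[ \int_{J_v}\theta\,d\Ha\le2\sum_k\int_{|t|>k/4}a_k\,dt\le8\int|t|\,p(t)\,dt, \]
and \eqref{coarea} gives \eqref{e8}.
\end{proof}

\begin{cor}\label{crit}
Suppose that, with $C$ independent of $N$,
\begin{equation}\label{H}
\int f_N|\om|\le\tfrac16|Df_N|(\R^n)+C\int f_N+C.
\end{equation}
Then $\int_{J_v}\theta\,d\Ha<\infty$.
\end{cor}

\begin{proof}
The H\"older and Sobolev inequalities give, for each $t>0$,
\[ \int f_N\le t|\Omega|+C_n|\{|v|>t\}|^{1/n}|Df_N|(\R^n). \]
Since $v$ is finite almost everywhere, we can fix $t$ so large that \eqref{H} becomes $\int f_N|\om|\le\frac14|Df_N|(\R^n)+C'$. By \eqref{e3},
\[ \int f_N|\om|\le\tfrac34\int f_N|\om|+C''. \]
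These integrals are finite because $f_N\le N$, so they are at most $4C''$. Let $N\to\infty$ and apply \eqref{e8}.
\end{proof}

It remains to prove \eqref{H} in each case of Theorem \ref{main}.

\section{Existence of size minimizers for $C^1$ boundaries in $\R^n$}\label{hardy}

In this section and the next, constants may depend on $Z$ and $v$, but not on $N$. In all three cases $\Ha^{n-2}(\Gamma\cap B(y,r))$ is comparable to $r^{n-2}$ for $y\in\Gamma$ and $r\le1$. It follows that $|\om|\le C/d$ and that $1/d$ is locally integrable.

\subsection{A Hardy inequality}

Assume (a) or (b). We need a substitute for $\nabla d$, and use the regularized distance of \cite{DFM}. Put
\[ I(x)=\int_\Gamma|x-y|^{1-n}\,d\Ha^{n-2}(y),\qquad X=-\zeta(d)\,\frac{\nabla I}{\max(|\nabla I|,c_0I^2)}. \]
Here $0\le\zeta\le1$ is smooth, equals $1$ near $0$ and vanishes on $[1,\infty)$. The constant $c_0>0$ is chosen below. On $\{d<1\}$ we have $I\ge c/d$ and $|\nabla^mI|\le Cd^{-1-m}$ for $0\le m\le2$. So $|X|\le1$ and $|\nabla X|\le C/d$. As $\Gamma$ is $\Ha$-null, $X\in W^{1,1}(\R^n)$.

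Mollifying $X$ shows that $\int f\dv X\le|Df|(\R^n)$ for bounded $f\in BV$. Hence
\begin{equation}\label{hardyineq}
\int f_N|\om|\le\tfrac16|Df_N|(\R^n)+C\int_{\Nn}\frac{f_N}{d},\qquad\text{where }\Nn=\{x\in\Omega\setminus\Gamma:|\om|>\tfrac16\dv X\}.
\end{equation}

Let $d(x_j)\to0$. Translate $x_j$ to the origin and dilate by $1/d(x_j)$. Call the sequence \emph{flat} if the images of $Z$ converge weakly to an oriented $(n-2)$-plane $P$ at distance $1$ from the origin, and the measures $\Ha^{n-2}$ on the images of $\Gamma$ converge to $\kappa\Ha^{n-2}\llcorner P$ for a constant $\kappa\geq1$. The upper density bound on $\Gamma$ gives $\kappa\le C$.

\begin{lem}\label{flat}
If $c_0$ is small enough, no flat sequence lies in $\Nn$.
\end{lem}

\begin{proof}
By the upper density bound, the tails of the rescaled integrals defining $\om$ and $I$ are uniformly small. So these integrals converge near the origin, with all derivatives, to those of the plane. With $r=\dist(\cdot,P)$, the limits satisfy $|\om|=1/(2\pi r)$ and $I=c_n\kappa/r$. If $c_0$ is small, then $|\nabla I|>c_0I^2$ in the limit. The rescaled fields $X$ therefore converge in $C^1$ near the origin to $\nabla r$, whose divergence is $1/r$. Thus
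\[ d(x_j)|\om(x_j)|\to\frac1{2\pi}<\frac16,\qquad d(x_j)\dv X(x_j)\to1.\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{main}(a)}

If $\Gamma$ is a compact $C^1$ submanifold, every sequence with $d(x_j)\to0$ has a flat subsequence. By Lemma \ref{flat}, $d$ is bounded below on $\Nn$. So \eqref{hardyineq} implies \eqref{H}, and Corollaries \ref{crit} and \ref{reduce} complete the proof. \qed

\section{Existence of size minimizers for curves in $\R^3$}\label{curves}

In this section $n=3$ and $Z$ is as in (b) or (c).

\subsection{A pointwise bound}

Minimizing partitions are known to be locally finite \cite{MT}. We need a uniform version of this fact.

\begin{lem}\label{finite}
There are absolute constants $m_0$ and $c>0$ with the following property. Let $w$ be a step function on $B_5\subset\R^3$ that minimizes $\Ha(J_w)$ under compactly supported changes. Then $w$ takes at most $m_0$ values on $B_2$, up to null sets. Any two values taken on $B_1$ are joined by a chain of values in which consecutive level sets share an interface of area at least $c$ in $B_2$.
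\end{lem}

\begin{proof}
Enumerate the level sets $E_1,E_2,\dots$ in any order, and put $V_m(r)=\sum_{i>m}|E_i\cap B_r|$. Let $1\le l\le m$. We make two comparisons, valid for almost every $r$.

Giving one common value to all $E_i\cap B_r$ with $i>l$ shows that the interfaces among these sets have total area at most $V_l'(r)$. For $j\le l$, giving the value of $E_j$ to all $E_i\cap B_r$ with $i>m$ shows that their interfaces with $E_j$ have total area at most $V_m'(r)$. By the isoperimetric inequality,
\begin{equation}\label{elim}
\sum_{i>m}|E_i\cap B_r|^{2/3}\le C\big(V_l'(r)+lV_m'(r)\big).
\end{equation}

Let $W_m(r)$ be the volume left in $B_r$ after its $m$ largest level sets are removed. If nonnegative numbers satisfy $\sum x_i^{2/3}\le b$, then all but the $m$ largest have sum at most $b^{3/2}m^{-1/2}$. Order the $E_i$ by their volume in $B_{r'}$ and average \eqref{elim} over $(r,r')$. We obtain
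\[ W_{2m}(r)\le Cm^{-1/2}\left(\frac{W_l(r')+lW_m(r')}{r'-r}\right)^{3/2}. \]
Suppose that $W_m(r')\le Cm^{-a}$ for all $m$. Taking $l=\lceil m^{a/(1+a)}\rceil$ gives $W_m(r)\le C'm^{-a'}$ for all $m$, where
\[ a'=\frac12+\frac{3a^2}{2(1+a)}\ge a+\frac15. \]
Start with $a=0$ at radius $4$. After twenty steps we have $W_m(3)\le Cm^{-4}$.

Now order the $E_i$ by volume in $B_3$. With $l=m$, \eqref{elim} gives $V_m^{2/3}\le CmV_m'$. So $V_m(2)>0$ would imply $W_m(3)\ge cm^{-3}$, which fails for some absolute $m=m_0$. This proves the first assertion.

Let $E$ be a single level set, and $V(r)=|E\cap B_r|$ for $r<2$. Giving $E\cap B_r$ each of the other values in turn yields $V^{2/3}\le Cm_0V'$. So $V(1)>0$ implies $V(2)\ge c_1>0$. If the second assertion failed, $B_2$ would split into two unions of level sets, each of volume at least $c_1$, with an interface of area at most $m_0^2c$. For small $c$ this contradicts the relative isoperimetric inequality.
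\end{proof}

\begin{prop}\label{point}
$|v|\le C/d$ almost everywhere.
\end{prop}

\begin{proof}
Write $U_x=B(x,d(x)/10)$. Lemma \ref{finite} applies to $v$ minus a branch of $\phi$, with $U_x$ in the role of $B_1$. The branch has bounded oscillation because $|\om|\le C/d$. For $\delta\le1$, the set $\Omega\cap\{d>\delta\}$ is covered by $C/\delta$ balls $U_x$. So the essential values of $v$ on $\{d>\delta\}$ lie in a set $Y\subset\R$ of measure at most $C/\delta$.

Let $\alpha_k=\Ha(\{\theta=k\})$. By Lemma \ref{mode} and \eqref{coarea},
\[ k\alpha_k=\int a_k\,dt\le\alpha_k|Y|+\int_{\R\setminus Y}p\,dt\le\frac{C\alpha_k}{\delta}+\int_{\{d\le\delta\}}|\om|\le\frac{C\alpha_k}\delta+C\delta. \]
Taking $\delta=2C/k$ for large $k$, we find $\alpha_k\le C'k^{-2}$. So for $x\in\Omega$, the jump across an interface of area at least $c\,d(x)^2$ is at most $C/d(x)$. By Lemma \ref{finite}, the essential oscillation of $v$ on $U_x$ is at most $C/d(x)$.

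Fix $x\in\Omega\setminus\Gamma$. Since $\int_{B(x,r)}d^{-3/2}\le Cr^{3/2}$ for all $r$, and $d\ge d(x)/2$ on $B(x,d(x)/2)$, summing over dyadic shells gives
\[ \int_{\R^3}|y-x|^{-2}d(y)^{-3/2}\,dy\le Cd(x)^{-1/2}. \]
Hence $\int d^{-3/2}\,d\Ha^1\le Cd(x)^{-1/2}$ along some ray from $x$. Move out along this ray from $x_0=x$, with $|x_{i+1}-x_i|=d(x_i)/10$. Then $\sum d(x_i)^{-1/2}\le Cd(x)^{-1/2}$, and so $\sum1/d(x_i)\le C/d(x)$. Consecutive balls $U_{x_i}$ overlap. After finitely many steps we leave $\Omega$, where $v=0$. Adding the oscillations proves the bound.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}

By \eqref{hardyineq} and Proposition \ref{point}, \eqref{H} follows once we show $\int_{\Nn}d^{-2}<\infty$. This is a square function estimate of the kind used by Jones \cite{Jon}. We may work near one component of $\Gamma$. Let $\gamma$ be its periodic arclength parametrization, and put
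\[ d\eta(t,\ell)=|\gamma(t+\ell)+\gamma(t-\ell)-2\gamma(t)|^2\,\ell^{-3}\,dt\,d\ell, \]
where $t$ ranges over one period and $\ell>0$. By Plancherel's theorem the total mass of $\eta$ is a constant times $\int|\gamma'|^2$, hence finite.

We claim that there is $L>1$ with the following property. If $x\in\Nn$, $\delta\le d(x)<2\delta$, $\delta<L^{-2}$, and $\gamma(s)$ is a point of $\Gamma$ nearest to $x$, then
\begin{equation}\label{beta}
\eta\big(\{|t-s|<L\delta,\ \delta/L<\ell<L\delta\}\big)\ge\delta/L.
\end{equation}
Otherwise take counterexamples $x_j$ with $L\to\infty$. A subsequence of the rescaled parametrizations converges locally uniformly to a map whose second differences vanish. This map is affine. Since $\gamma$ is bi-Lipschitz on the circle, the limit is nonconstant and the rest of $\Gamma$ escapes to infinity. So the subsequence is flat, contrary to Lemma \ref{flat}.

Let $\eta_\delta=\eta(\{\delta/L<\ell<L\delta\})$. A $\delta$-separated set of parameters satisfying \eqref{beta} has at most $C\eta_\delta/\delta$ elements. Thus $\Nn\cap\{\delta\le d<2\delta\}$ is covered by that many balls of radius $3\delta$, and the integral of $d^{-2}$ over it is at most $C\eta_\delta$. The sum over dyadic $\delta$ is finite. \qed

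\subsection{Proof of Theorem \ref{main}(c)}

Multiplicities spoil the constant $1/2\pi$, and we use stationarity instead. Near $\Gamma$, and off it, $d$ is $C^2$ and $\nabla^2d=e\otimes e/d+O(1)$, where $e$ is a unit vector orthogonal to $\nabla d$. Now let $X=\zeta(d)\nabla d$, with the cutoff $\zeta$ supported in this region. Then $\dv X\ge1/d-C$.

Comparison with diffeomorphisms supported in small balls shows that $J_v$ is stationary in $\R^3\setminus\Gamma$. Let $0\le\chi\le1$ be smooth, nondecreasing and zero near $0$. Since $1-(e\cdot\nu)^2\ge(\nabla d\cdot\nu)^2$, the tangential divergence of $\chi(d)X$ on $J_v$ is at least $\chi(d)(X\cdot\nu)^2/d-C$, with $C$ independent of $\chi$. Its integral is zero. Letting $\chi\uparrow1$ gives
\begin{equation}\label{stat}
\int_{J_v}\frac{(X\cdot\nu)^2}{d}\,d\Ha<\infty.
\end{equation}

Let $j_N$ be the absolute jump of $f_N$. Proposition \ref{point} gives $j_N\le C/d$. The field $X\in W^{1,1}$ is bounded and continuous off $\Gamma$, and $|Df_N|(\Gamma)=0$. So for each $\e>0$,
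\[ \int f_N\dv X\le\int|\om|+\int_{J_v}j_N|X\cdot\nu|\,d\Ha\le\int|\om|+\e|Df_N|(\R^3)+\frac C\e\int_{J_v}\frac{(X\cdot\nu)^2}d\,d\Ha. \]
Since $|\om|\le C\dv X+C$, a small $\e$ and \eqref{stat} yield \eqref{H}. \qed

\section{A rectifiable boundary with no size minimizer}\label{example}

We first construct cycles for which every filling of nearly least size has a mass far above the isoperimetric bound. The film is forced to form a long corridor, and the multiplicity of the walls grows along it. In this section $n\ge3$, constants depend only on $n$, $q$ is a large integer, and
\[ R=q^3,\qquad L=(q^2R^n)^{1/(n-2)}\ge R. \]

\subsection{The corridor}

Tile $\R^n$ by unit cubes centered at the points of $\Z^n$. We choose a simple path along the edges of the lattice $10\Z^n$, with diameter at most $CR$ and length comparable to $R^n$. For $n\ge4$ any such path will do.

For $n=3$ we also require that the path cross the square
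\[ \Pi=[\tfrac12,20R+\tfrac12]^2\times\{\tfrac52\} \]
exactly $R^2$ times, always upward. This is the coil behind the four-thirds power law for linking numbers of thick curves \cite{Buc}. Explicitly, take the spiral in the $(x,z)$-plane whose $j$-th turn, $1\le j\le R$, joins in order $10$ times the points
\[ (0,-j),\ (j,-j),\ (j,j),\ (-j,j),\ (-j,-j-1),\ (0,-j-1). \]
In the planes $y=10,20,\dots,10R$, place alternately this spiral and its mirror image under $x\mapsto-x$ traversed backward. Join consecutive spirals by edges in the $y$ direction.

The cubes $Q_1,Q_2,\dots$ visited by the path are \emph{rooms}, and the other cubes are \emph{outside}. A face between consecutive rooms is a \emph{door}. The other faces of rooms are \emph{walls}, cooriented into the room. For $n=3$ the faces in $\Pi$ that are not doors are also walls, cooriented downward. Let $\Sigma$ be the set of walls, so that $\#\Sigma\le CR^n$. Every face that is not a wall is \emph{open}.

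Let $N_i$ be the number of crossings of $\Pi$ before $Q_i$, with $N_i=0$ for $n\ge4$. Put
\[ s_F=3q^2i+q^2R^2N_i\ \text{ for walls }F\text{ of }Q_i,\qquad s_F=q^2R^2\ \text{ for walls }F\subset\Pi, \]
and let $S=\sum_{F\in\Sigma}s_FF$. Coorient the doors along the path and $\Pi$ downward. Then
\begin{equation}\label{S}
S=3q^2\Big(\sum_iiD\mathbf 1_{Q_i}-\sum\text{doors}\Big)+q^2R^2\Big(\sum_iN_iD\mathbf 1_{Q_i}+\Pi\Big),
\end{equation}
where the second term is absent for $n\ge4$. Hence $\M(\p S)\le Cq^2R^n=CL^{n-2}$.

Let $h$ be a finitely supported integer valued function on the cubes. Write $[h]_F$ for its jump across $F$, and $b(h)$ for the number of open faces across which it jumps.

\begin{lem}\label{discrete}\mbox{}
\begin{enumerate}
\item At most $C(1+b(h))$ walls satisfy $|s_F+[h]_F|\le q^2$.
\item If $b(h)=0$, then $\sum_{F\in\Sigma}|s_F+[h]_F|\ge cqL^{n-1}$.
\end{enumerate}
\end{lem}

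\begin{proof}
The rooms force only bounded detours. So two outside cubes with centers at distance at most $6$ can be joined through open faces by a bounded chain of outside cubes, unless $n=3$ and they lie near $\Pi$ on opposite sides of it. In that case both can be joined by bounded chains to one nearby loop of the form
\[ \{y=10j+5,\ \max(|x|,|z|)=10j'+5\},\qquad j\in\Z,\ j'\in\Z,\ j'\ge0. \]
These loops are pairwise disjoint, visit only outside cubes, and cross $\Pi$ at most once. We complete the chain along the arc of the loop that avoids $\Pi$. Each face is used in this way by a bounded number of pairs of cubes.

Call a cube \emph{bad} if $h$ is not constant on the outside cubes centered within distance $3$ of its center. By the preceding paragraph there are at most $Cb(h)$ bad cubes.

A wall in $\Pi$ with $|s_F+[h]_F|\le q^2$ has $[h]_F\ne0$, so it adjoins a bad cube. Next, discard each room that is bad or has a door across which $h$ jumps. The other rooms form at most $1+Cb(h)$ runs of consecutive indices. On the walls of one run $[h]_F$ is constant, while $s_F$ increases by at least $3q^2$ from room to room. So at most one room of each run contributes. This proves (1).

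If $b(h)=0$, then $h$ vanishes on the outside cubes and is constant on the rooms. For $n\ge4$ the sum in (2) is then at least $cq^2R^{2n}$, while $L^{n-1}\le q^3R^{3n/2}$. For $n=3$, the values of $s_F$ on the first third and on the last third of the spirals differ by at least $cq^2R^4$. So the sum is at least $cq^2R^7=cqL^2$.
\end{proof}

\subsection{Pinning the walls}

We add wires that hold the film on the walls. For a wall $F$ and $y\in F$, let
\[ \delta(y)=\dist(y,\p F),\qquad F_t=\{\delta>t\},\qquad\psi(y)=\min\Big(q^2,\Big\lfloor q\log\frac1{2\delta(y)}\Big\rfloor\Big). \]
Define
\[ T^q=\sum_{F\in\Sigma}(s_F+\psi)F,\qquad Z^q=\p T^q. \]
The boundary of $\psi F$ is a signed sum of $2q^2$ boundaries of concentric cubes. Hence $\M(Z^q)\le CL^{n-2}$. Write $\m(Z)$ for the infimum of size among integral currents with boundary $Z$. Then $\m(Z^q)\le\Sz(T^q)\le\#\Sigma$.

\begin{lem}\label{frame}
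Suppose that $E\subset F$ has locally finite perimeter in the interior of $F$, and fills at most three quarters of $F_{1/4}$. Then for $0\le j<q^2$,
\[ \Ha(E\cap\{\psi=j\})\le\frac Cq\int_{\p^*E}\delta\,d\Ha^{n-2}. \]
\end{lem}

\begin{proof}
Apply the trace and Poincar\'e inequalities in the cube $F_{\min(t,1/4)}$. For almost every $t\in(0,1/2)$ they give
\[ \Ha^{n-2}(E\cap\p F_t)\le CP(E;F_{\min(t,1/4)})\le\frac Ct\int_{\p^*E}\delta\,d\Ha^{n-2}. \]
Integrate over $e^{-(j+1)/q}<2t\le e^{-j/q}$.
\end{proof}

\begin{prop}\label{heavy}
There is $\lambda\in(0,1)$ such that, for large $q$, every integral current $T$ with $\p T=Z^q$ and $\Sz(T)\le\m(Z^q)+\lambda$ has $\M(T)\ge cqL^{n-1}$.
\end{prop}

\begin{proof}
Write $T=T^q+Du$, with $u\in BV(\R^n;\Z)$ compactly supported. Let $K$ be the set where $T$ has nonzero multiplicity. Off the walls, $K=J_u$.

\emph{Step 1: choice of a neighborhood of the walls.} Near a wall $F$ use coordinates $(y,z)\in F\times\R$. For $1/4<\sigma<1/2$ the \emph{lenses} $\{|z|<\sigma\delta(y)\}$ of distinct walls are disjoint. Let $e(\sigma)$ be the area of $K$ outside all lenses, and put
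\[ f_F(y)=u(y,\sigma\delta(y))-u(y,-\sigma\delta(y)). \]
The function $z/\delta(y)$ has gradient at most $C/\delta$ on the lenses. So slicing and the coarea formula show that, for almost every $\sigma$, each $f_F$ is locally $BV$ and
\[ \sum_F\int_{J_{f_F}}\delta\,d\Ha^{n-2}\le-Ce'(\sigma). \]
The nonincreasing function $\log(e+1/q)$ has oscillation at most $C\log q$. For large $q$ we therefore have $-e'\le\sqrt q\,(e+1/q)$ on a set of positive measure. Fix a generic $\sigma$ in this set and write $e=e(\sigma)$. Then
\begin{equation}\label{slice}
\sum_F\int_{J_{f_F}}\delta\,d\Ha^{n-2}\le C\sqrt q\,(e+1/q).
\end{equation}

\emph{Step 2: dominant values.} For each cube $Q$, let $Q^\sigma$ be its interior with the closed lenses removed. These domains are uniformly bi-Lipschitz to a ball, by radial maps. Put $e_Q=\Ha(J_u\cap Q^\sigma)$, so that $\sum e_Q\le e$. Let $h(Q)$ be a value of $u$ that occupies the largest volume in $Q^\sigma$. Apply the relative isoperimetric and trace inequalities to each of the other level sets. They show that the trace of $u$ on $\p Q^\sigma$ equals $h(Q)$ outside a set of area $Ce_Q$.

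If $h$ jumps across an open face $F$ between $Q$ and $Q'$, then $1\le C(e_Q+e_{Q'})+\Ha(J_u\cap F)$. Hence
\begin{equation}\label{b}
b(h)\le Ce,\qquad\sum_{F\in\Sigma}\Ha(\{f_F\ne[h]_F\})\le Ce.
\end{equation}

\emph{Step 3: the holes are small.} For almost every $y\in F$, the signed multiplicities of $T$ along the normal segment through $y$, within the lens, add up to $f_F(y)+s_F+\psi(y)$. Let $H_F\subset F$ be the set where this number vanishes. The part of $K$ in the lens projects onto almost all of $F\setminus H_F$. So $\Sz(T)\ge\#\Sigma-\sum\Ha(H_F)+e$, and therefore
\begin{equation}\label{holes}
e\le\lambda+\sum_F\Ha(H_F).
\end{equation}

The set $\{\psi=q^2\}$ has area at most $C\exp(-q)$. On the rest of $H_F$, each value $l$ of $f_F$ occurs only within the single frame $\{\psi=-s_F-l\}$. Lemma \ref{frame} applies to $\{f_F=l\}$ for all but at most one $l$. These values contribute at most $Cq^{-1}\int_{J_{f_F}}\delta$ in total.

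An exceptional value $l$ contributes at most the area of one frame, which is at most $C/q$. It contributes nothing unless $|s_F+l|\le q^2$. By \eqref{b}, an exceptional value differs from $[h]_F$ for at most $Ce$ walls. So by Lemma \ref{discrete}(1) and \eqref{b}, at most $C(1+e)$ walls have an exceptional contribution. With \eqref{slice} and \eqref{holes} we obtain
\[ e\le\lambda+CR^n\exp(-q)+\frac C{\sqrt q}\Big(e+\frac1q\Big)+\frac Cq(1+e). \]
For large $q$ this gives $e\le2\lambda$.

\emph{Step 4: the mass.} If $\lambda$ is small, \eqref{b} now shows that $b(h)=0$, and that $f_F=[h]_F$ on at least half of each wall. Hence
\[ \M(T)\ge\sum_F\int_F|f_F+s_F+\psi|\ge\frac12\sum_F\big(|s_F+[h]_F|-q^2\big). \]
Since $q^2\#\Sigma\le CL^{n-2}$, Lemma \ref{discrete}(2) finishes the proof.
\end{proof}

\subsection{Separating boundaries}

The next lemma is a variant of the classical projection argument for orthogonal planes.

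\begin{lem}\label{cones}
Let $Z'$ and $Z''$ be integral $(n-2)$-cycles supported in two opposite solid circular cones with a common vertex and half-angle $\pi/4$. Suppose that $\p T=Z'+Z''$ and $\Sz(T)\le\m(Z')+\m(Z'')+\lambda$. Then some integral current $T''$ has $\p T''=Z''$, $\Sz(T'')\le\m(Z'')+\lambda$ and $\M(T'')\le\M(T)$.
\end{lem}

\begin{proof}
Take the vertex as origin, and let $\pi',\pi''$ be the nearest point projections onto the cones. The cones are polar to each other. So each projection collapses the other cone to the vertex, and $\pi'+\pi''$ is the identity (Moreau's decomposition). Since $\pi'$ is the projection onto a convex set, it follows that
\[ |\pi'x-\pi'y|^2+|\pi''x-\pi''y|^2\le|x-y|^2. \]
On a tangent plane of dimension $k=n-1$, the Hilbert--Schmidt norms thus satisfy $|d\pi'|^2+|d\pi''|^2\le k$. As $k\ge2$, the Jacobian of $\pi'$ is at most $(|d\pi'|^2/k)^{k/2}\le|d\pi'|^2/k$, and likewise for $\pi''$. The area formula gives $\Sz(\pi'_\#T)+\Sz(\pi''_\#T)\le\Sz(T)$. These two currents have boundaries $Z'$ and $Z''$. Take $T''=\pi''_\#T$.
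\end{proof}

\subsection{Proof of Theorem \ref{counter}}

Orthogonal projection onto $\R^{k+1}$ does not increase size, so we may assume $n=k+1$. Let $D_j$ be the ball of radius $2^{-j}/10$ about $(2^{-j},0,\dots,0)$.

We choose cycles $Z_j$ in $D_j$ inductively. Each $Z_j$ is a translate of some $Z^q$ dilated by $\e_j/L$. Whatever $q$ is, $Z_j$ has diameter at most $C\e_j$ and mass at most $C\e_j^{n-2}$, and it bounds a cone $C_j$ of mass at most $C\e_j^{n-1}$. First fix $\e_j\le2^{-j}$ so small that $Z_j$ fits inside $D_j$ and $\M(C_j)\le2^{-j-2}\lambda_i$ for all $i<j$. Then take $q$ large. By Proposition \ref{heavy} there is $\lambda_j\in(0,1)$ such that
\begin{equation}\label{big}
\p T=Z_j\ \text{ and }\ \Sz(T)\le\m(Z_j)+\lambda_j\quad\text{imply}\quad\M(T)\ge j.
\end{equation}

Next we turn $\sum Z_j$ into a sphere. By \eqref{S} and the definition of $\psi$, the cycle $Z^q$ is a signed sum of at most $Cq^2R^n$ boundaries of flat $(n-1)$-cubes, of total measure at most $CL^{n-2}$. Shrink each cube slightly within its hyperplane and round its corners, moving the copies of $\Pi$ least. This yields disjoint smooth spheres.

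Join these spheres in the pattern of a tree by disjoint arcs of bounded length, and form oriented connected sums along the arcs with very thin tubes. The result is one smooth sphere, still of measure at most $CL^{n-2}$. It differs from $Z^q$ by the boundary of a current of arbitrarily small mass. Do this for each $Z_j$. For $j\ge2$, join the $j$-th sphere to the previous one in the same way, along an arc of length at most $C2^{-j}$ in the convex hull of $D_{j-1}\cup D_j$.

Let $\Gamma$ be this infinite connected sum together with the origin. It is a topological sphere of finite measure, smooth except at the origin. As a current,
\[ \Gamma=\sum_j(Z_j+\p P_j), \]
where $P_1$ is supported in $D_1$, and $P_j$ in the convex hull of $D_{j-1}\cup D_j$ for $j\geq 2$. We arrange that $\M(P_j)\le2^{-j-2}\lambda_i$ for all $i\le j$.

Suppose that $T$ has least size among integral currents with boundary $\Gamma$. Fix $j\ge2$ and put
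\[ Z'=\sum_{i<j}(Z_i+\p P_i),\qquad W=\sum_{i>j}C_i+\sum_{i\ge j}P_i. \]
Then $\Gamma=Z'+Z_j+\p W$ and $\Sz(W)\le\M(W)\le\lambda_j/2$. By minimality, $\Sz(T)\le\m(Z')+\m(Z_j)+\lambda_j/2$. So $T-W$ has boundary $Z'+Z_j$ and size at most $\m(Z')+\m(Z_j)+\lambda_j$.

The cycles $Z'$ and $Z_j$ lie in opposite cones of half-angle $\pi/4$ about the first axis, with vertex $(\frac32 2^{-j},0,\dots,0)$. Lemma \ref{cones} and \eqref{big} give
\[ j\le\M(T-W)\le\M(T)+1. \]
This holds for every $j\ge 2$, which is impossible. \qed

\begin{remarks}\mbox{}
\begin{itemize}
\item When $n=k+1$, the sphere of Theorem \ref{counter} has a spanning set of least area, by Propositions \ref{dict}, \ref{exist} and \ref{closed}. No integral current with boundary $\Gamma$ is supported in that set, since it would minimize size. For this boundary the answer to question (1) is yes, and the answers to (2) and (3) are no.
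\item Integral currents do not include nonorientable films. These can be modeled by chains modulo $m\ge2$ \cite{Fle}. There size bounds mass, so the difficulty treated in this paper does not occur.
\item We do not know whether Theorem \ref{main} holds for smooth boundaries of codimension greater than two. For $n\ge4$ we also leave open the cases of Lipschitz boundaries and of arbitrary multiplicities. Finally, we have shown that $\theta$ is integrable, but not that it is bounded.
\end{itemize}
\end{remarks}

\end{document}
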